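# Near-optimal oracle-efficient adversarial contextual bandits without access to the context distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study contextual bandits with $K$ actions, $N$ policies, i.i.d. contexts from an unknown distribution, and losses chosen by an adaptive adversary. The policy class is accessible only through an offline optimization oracle. We give a polynomial-time algorithm whose regret is $\widetilde O(\sqrt{KT\log N})$ with high probability. This is optimal up to logarithmic factors. The best previous bound in this model was $\widetilde O(K^{2/3}T^{2/3}(\log N)^{1/3})$. A square-root rate was known only with sampling access to the context distribution, against an oblivious adversary, and in expectation. Like the primal-dual algorithm for bandits with knapsacks, one step of ours applies multiplicative updates to a small set of prices (here, noise rates) instead of to the policies.

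## 1. The problem and the result

Let $\Pi$ be a class of at most $N$ policies $\pi:\mathcal X\to[K]$, and let $K,N,T\ge2$. In round $t=1,\dots,T$:

1. A context $x_t$ is drawn from an unknown distribution $D$, independently of the past. The algorithm sees it and forms a distribution $P_t$ on $[K]$.
2. The adversary, knowing $x_t$, $P_t$ and the entire past, chooses $\ell_t\in[0,1]^K$.
3. The algorithm draws $a_t\sim P_t$ with fresh randomness and observes only $\ell_t(a_t)$.

The regret is
$$\mathrm{Reg}=\sum_t\ell_t(a_t)-\min_{\pi\in\Pi}\sum_t\ell_t(\pi(x_t)).$$
The algorithm accesses $\Pi$ through a *value oracle*. Given a list of triples $(x,a,w)$, the oracle returns $\max_\pi\sum w\,\mathbf 1\{\pi(x)=a\}$. One call to a cost-sensitive classification oracle implements it.

### Previous results

Exp4 [3] has regret $O(\sqrt{KT\log N})$ but enumerates $\Pi$. This rate is optimal up to a factor $\sqrt{\log K}$, even for i.i.d. losses [1]. For i.i.d. losses it is attained, up to logarithmic factors, with an oracle [2, 8]. With adversarial contexts an oracle does not suffice in general [9].

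Syrgkanis et al. [15] asked whether an oracle-based algorithm can attain this rate with i.i.d. contexts and adversarial losses. The known bounds on expected regret are as follows, ignoring logarithms in $K$ and $T$.

| Work | Needs extra samples from $D$ | Regret |
|---|---|---|
| Rakhlin and Sridharan [14] | yes | $T^{3/4}K^{1/2}(\log N)^{1/4}$ |
| Syrgkanis et al. [15] | yes | $(KT)^{2/3}(\log N)^{1/3}$ |
| Banihashem et al. [6] | yes | $T^{2/3}(K\log N)^{1/3}$ |
| Banihashem and Hajiaghayi [5], oblivious adversary | yes | $\sqrt{KT\log N}$ |
| Wu, Sima and Szpankowski [16] | no | $(K^{2/3}(\log N)^{1/3}+K)\,T^{4/5}$ |
| Buzaglo and Hazan [7], adaptive adversary | no | $(KT)^{2/3}(\log N)^{1/3}$ |
| **This paper**, adaptive adversary | **no** | $\sqrt{KT\log N}$ |

For unknown $D$ and full feedback, square-root regret was recently obtained in [7, 17].

### What is new

**Theorem 1.** There is an algorithm that, given $K,N,T$ and $\beta\in(0,1)$, satisfies
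$$\mathrm{Reg}=O\Big(\sqrt{KT\log(NT/\beta)}\,\log^2T\Big)$$
with probability at least $1-\beta$, for every $D$ and every adaptive adversary. It sees no contexts other than $x_1,\dots,x_T$. It makes $O(K^3T^3\log^2T)$ oracle calls, each on at most $T+1$ triples with integer weights, and runs in polynomial time.

Taking $\beta=1/T$ gives a bound in expectation. The result extends to infinite classes, under the usual measurability assumptions.

**Corollary 2.** If $\Pi$ has Natarajan dimension $d\ge1$, the same algorithm achieves regret $O\big(\sqrt{KTd\log(KT/\beta)}\,\log^2T\big)$ with probability at least $1-\beta$.

We have not optimized the logarithmic factors or the number of oracle calls. The $T^{2/3}$ algorithms of [6, 7] use only $O(K)$ calls per round.

### Ideas and credit

The multiplicative form of our price update comes from PrimalDualBwK, the algorithm of Badanidiyuru, Kleinberg and Slivkins [4]. It updates resource prices multiplicatively, best-responds to those prices, and uses optimistic estimates.

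Here a resource is a pair consisting of a past context and an action. Its price is the rate at which noise is placed on that pair, and the oracle supplies the best response. A price doubles whenever doubling costs little in a potential function. It can double only $O(\log T)$ times, so each resource has a small total budget.

We also build on the following ideas:

- Noise tuned to each context and action, analyzed through an information bound, appears in [5].
- Lemma 4 adapts the argument of [7] that describes the set of leading policies by the few points on which they disagree.
- Representing an action distribution by a few sampled policies comes from [8].
- Our optimistic loss estimate is a form of implicit exploration [10, 13].

The obstacle to combining [5] and [7] is that importance weights range up to about $\sqrt T$. Large weights create too many near-ties for the description in [7] to stay short. We therefore run one learner for each scale of importance weights. Within a learner all weights are sparse integers, and only exact ties matter. The learners are kept consistent by *trading* loss on past contexts. Trades cancel for every comparator policy, and their profit pays for the learners' disagreement.

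## 2. The algorithm

Put $L=\ln(2NT/\beta)$. Play arbitrarily in round 1. For $n=1,2,4,\dots$, *epoch $n$* consists of rounds $n+1,\dots,\min(2n,T)$. It starts afresh, keeping only the *pool* of contexts $x_1,\dots,x_n$. Define
$$\gamma=\sqrt{L/(nK)},\qquad R=\sqrt{nKL}=nK\gamma=L/\gamma .$$

If $n<64KL$, play arbitrarily, so the epoch's regret is at most $n\le8R$. From now on assume $n\ge64KL$, which means $K\gamma\le1/8$. Set
$$p_j=\frac{2^{-j}}{4K}\quad(0\le j\le J),\qquad c_0=1,\qquad c_j=2p_j\quad(j\ge1),$$
where $J$ is the largest integer with $p_J\ge2\gamma$. We will use
$$p_J<4\gamma,\qquad J\le\log_2(1/\gamma)\le\log_2n,\qquad KL\le R,\qquad \sqrt{2K/n}\le K\gamma .$$

Let $\xi$ be the symmetric integer random variable with $\Pr(\xi=k)=2^{-|k|-1}$ for $k\ne0$. For integers $m\ge0$,
$$\Pr(\xi>m)=2^{-m-1},\qquad \mathbb E(\xi-m)_+=2^{-m}.\tag{1}$$

### Learners

There are learners $j=0,\dots,J$. Each has its own collection of independent random *sites*, which put integer weights on context–action pairs.

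**Pool sites.** Each $v\le n$ is a site with $K$ *coordinates* $i=(v,a)$. Each coordinate has a *price* $\theta_i\le1$, initially $2^{-j}$, and a *balance* $\mu_i\le1$, initially $0$. The site has the following mutually exclusive outcomes.

- For each $a$, with probability $p_j\theta_{(v,a)}$, coordinate $(v,a)$ *fires*: the site puts weight $\xi$ on $(x_v,a)$.
- For each $a$, with probability $p_j\mu_{(v,a)}$, the site puts a unit weight on $(x_v,a)$. This weight is $-1$ if $j=0$ and $+1$ if $j\ge1$.
- Otherwise the site is *silent*. This has probability at least $1-2Kp_j\ge1/2$.

**Data sites.** These are added during the epoch. A data site $v>n$ has one coordinate $i=(v,A_v)$, a price $\theta_i$, initially $\gamma$, and a bit $y_v$. It always puts weight $-y_v$ on $(x_v,A_v)$. With probability $\theta_i$ it fires and adds $\xi$ to that weight. Otherwise it is silent.

The *state* consists of all sites, prices, balances and bits. Given the state, the random *score* $Z_j(\pi)$ is the total weight on pairs $(x,a)$ with $\pi(x)=a$. The *gap* of a score $Z$ at $(x,a)$ is
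$$\max_{\pi(x)=a}Z(\pi)-\max_{\pi(x)\ne a}Z(\pi)\ \in\ \mathbb Z\cup\{\pm\infty\}.$$

For any context $x$, let $q_j(x,a)$ be the probability that the gap of $Z_j$ at $(x,a)$ is at least 1. This is the probability that all maximizers play $a$ at $x$.

For a coordinate $i=(v,a)$, let $g_i$ be the gap at $(x_v,a)$ when site $v$ is forced to be silent. Define
$$q_i^-=\Pr(g_i\ge1),\qquad q_i^+=\Pr(g_i\ge0),\qquad \delta_i=\mathbb E\,2^{-|g_i|}.$$
We write $q^\pm_{j,i}$ when the learner needs to be named. Note that $\sum_aq_j(x,a)\le1$ and $\sum_aq^-_{(v,a)}\le1$.

A hat denotes an empirical average over $5nK$ fresh draws of the score in the current state.

### Round $t$

1. **Price.** While some coordinate of some learner has $\theta_i<1$ and $\theta_i\hat\delta_i\le2\gamma$, replace $\theta_i$ by $\min(1,2\theta_i)$ and recompute that learner's estimates.

2. **Play.** Observe $x_t$. Let $u_a=\hat q_0(x_t,a)$, using the same draws for all $a$, so that $\sum_au_a\le1$. Obtain $P_t$ from $u$ by adding the missing mass to action 1.

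   If $u_a\ge p_J$, the *level* $j(a)$ is the least $j$ with $p_j\le u_a$, and we put $p(a)=p_{j(a)}$. Otherwise $a$ has no level and $p(a)=0$.

   Draw $A_t\in[K]$ and $U_t\in(0,1]$ independently and uniformly. If $U_t\le Kp(A_t)$, play $A_t$. Otherwise play $a$ with probability proportional to $P_t(a)-p(a)$. The action played has law $P_t$.

3. **Trade.** If $J\ge1$, then for each pool coordinate $i$ pick $j\ge1$ minimizing $\hat q^+_{j,i}$. If $\hat q^-_{0,i}-\hat q^+_{j,i}\ge2\gamma$, add $1/n$ to the balance of $i$ in learners $0$ and $j$. Make all these changes simultaneously.

4. **Record.** Add a data site with coordinate $(t,A_t)$ to every learner $j$ with $U_t\le Kp_j$. Its bit is 0 unless $j=j(A_t)$. In that case $A_t$ was played, and the bit is drawn as a Bernoulli variable with mean $(1-\gamma/p_j)\,\ell_t(A_t)$.

Balances never exceed 1, because an epoch has at most $n$ rounds. The locations of a learner's data sites depend only on the variables $(x_t,A_t,U_t)$ of the epoch. They are therefore independent of the pool, whatever the adversary does. This is the purpose of adding sites whose bit is 0.

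Call an epoch *accurate* if all its estimates are within $\gamma$ of their targets. At most $3n^6$ estimates are made. By Hoeffding's inequality each fails with conditional probability at most $2e^{-10L}$. So the epoch is accurate with probability at least $1-e^{-L}$.

Call a state *balanced* if every coordinate satisfies $\theta_i=1$ or $\theta_i\delta_i\ge\gamma$. In an accurate epoch, the state after step 1 is balanced, and a price is raised only when $\theta_i\delta_i\le3\gamma$.

## 3. A single learner

Fix a learner $j$ and write $p=p_j$ and $c=c_j$. Its *potential* is
$$\Phi_j=\frac1p\,\mathbb E\max_\pi Z_j(\pi).$$
For the analysis, let $\pi^*$ be the first maximizer of $Z_j$ in a fixed ordering of $\Pi$, and put $Q_j(x,a)=\Pr(\pi^*(x)=a)$. Then $q_j\le Q_j$.

All $O(\cdot)$ constants are absolute. We use the conventions $0/0=0$ and $\min(1,c/0)=1$, and an empty maximum of nonnegative terms is 0.

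**Lemma 1 (local changes).**

(a) Raising $\theta_i$ by $\varepsilon$ raises $\Phi_j$ by $\varepsilon\delta_i$ for a pool coordinate, and by $\varepsilon\delta_i/p$ for a data coordinate.

(b) $\partial\Phi_0/\partial\mu_i=-q^-_{0,i}$, and $\partial\Phi_j/\partial\mu_i=q^+_{j,i}$ for $j\ge1$.

(c) Adding a fixed weight $-1$ on $(x,a)$ lowers $\Phi_j$ by $q_j(x,a)/p$.

(d) If every balance rises by at most $1/n$, the probability $z$ of any event determined by the site weights changes by at most $\sqrt{2z/n}$.

*Proof.* Adding weight $w$ to a pair with finite gap $g$ changes the maximum by $(g+w)_+-g_+$. The change is $0$ if $g=-\infty$ and $w$ if $g=+\infty$. For $w=1$ the change is $\mathbf 1\{g\ge0\}$, and for $w=-1$ it is $-\mathbf 1\{g\ge1\}$. For $w=\xi$ its mean is $2^{-|g|}$, by symmetry and (1). Raising a price or a balance moves probability from silence to the corresponding outcome. This proves (a)–(c).

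For (d), consider one pool site. The outcome "weight $1$ on action $a$" has probability at least $p\theta_i/4\ge Kp^2$, and so does "weight $-1$ on action $a$". At most $K$ such probabilities change, each by at most $p/n$. Silence has probability at least $1/2$, which changes by at most $1/(4n)$.

So the $\chi^2$-divergence of the site's new law from its old law is at most $1/n^2+1/(8n^2)$. For the product of all sites it is at most $(1+9/(8n^2))^n-1\le2/n$. Cauchy–Schwarz gives the claim. ∎

Let $\lambda_i$ be the probability that $i$ fires. It equals $p\theta_i$ for a pool coordinate and $\theta_i$ for a data coordinate. Put $r_i=q_i^-+\delta_i\le2$.

**Lemma 2 (information bound).** In every state, $\sum_i\lambda_i\delta_i^2/r_i\le8L$.

*Proof.* For $i=(v,a)$ write $\pi_i=\mathbf 1\{\pi(x_v)=a\}$. Let $S_i$ be the sign of the site's variable $\xi$ if $i$ fires, and $0$ otherwise. Sites are independent, at most one coordinate fires at each, and $\cosh b\le e^{b^2/2}$. So for any constants $b_i$ and any fixed $\pi$,
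$$\mathbb E\exp\sum_i\pi_i\big(b_iS_i-b_i^2S_i^2/2\big)\le1 .$$
Summing over $\pi$ and applying Jensen's inequality gives
$$\mathbb E\sum_i\pi^*_i\big(b_iS_i-b_i^2S_i^2/2\big)\le\ln N.\tag{2}$$

Condition on $i$ firing and on the other sites, which determine $g=g_i$. Then $\pi^*_i=1$ if $g+\xi>0$, and $\pi^*_i=0$ if $g+\xi<0$.

- If $g\ge0$, every $\xi>0$ gives $\pi^*_i=1$, and every $\xi<-g$ gives $\pi^*_i=0$.
- If $g<0$, every $\xi<0$ gives $\pi^*_i=0$, and every $\xi>|g|$ gives $\pi^*_i=1$.

In both cases, (1) shows that the conditional mean of $\pi^*_iS_i$ is at least $2^{-|g|-1}$. The conditional mean of $\pi^*_i$ is at most $\mathbf 1\{g\ge1\}+2^{-|g|}$. Hence
$$\mathbb E\,\pi^*_iS_i\ge\lambda_i\delta_i/2,\qquad \mathbb E\,\pi^*_iS_i^2\le\lambda_ir_i .$$
Take $b_i=\delta_i/(2r_i)$ in (2). ∎

For a pool coordinate define
$$\tau_i=q_i^+-q_i^-=\Pr(g_i=0),\qquad \varphi_i=\tau_i\min(1,c/q_i^+).$$

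**Lemma 3 (few ties on the pool).** In a balanced state:

(a) $p\sum_{\rm pool}\delta_i+\sum_{\rm data}\delta_i=O(R)$;

(b) $\sum_{\rm pool}\varphi_i=O(R)$;

(c) $\sum_{v\le n}\sum_a\big(q^-_{(v,a)}-Q_j(x_v,a)\big)_+=O(R)$.

*Proof.* Since $\tau_i\le\delta_i$ and $\tau_i/q_i^+\le\delta_i/r_i$, we have $\varphi_i\le\delta_i\min(1,c/r_i)$. To prove (a) and (b), split the coordinates into three groups.

*Coordinates with $\theta_i<1$.* Here $\theta_i\delta_i\ge\gamma$. Summing over this group, Lemma 2 gives
$$p\sum_{\rm pool}\delta_i/r_i+\sum_{\rm data}\delta_i/r_i\le8L/\gamma=8R .$$
Since $r_i\le2$, the group contributes at most $16R$ to (a). For $j\ge1$ we have $c=2p$, so it contributes at most $16R$ to (b). For $j=0$ it contains no pool coordinates, because their prices start at 1.

*Data coordinates with $\theta_i=1$.* There are at most $n$ of these. Cauchy–Schwarz and Lemma 2 give $\sum\delta_i\le\sqrt{8L\cdot2n}\le4R$.

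*Pool coordinates with $\theta_i=1$.* Let $s=\sum\delta_i$ over this group. We have $\sum\delta_i^2/r_i\le8L/p$ and $\sum r_i\le n+s$. Hence $s^2\le(8L/p)(n+s)$, and so
$$s\le8L/p+\sqrt{8nL/p}.$$
This gives $ps=O(R)$, which completes (a). For $j=0$ it gives $s=O(R)$, which proves (b) in that case. For $j\ge1$, use $r\min(1,c/r)^2\le c$ and Cauchy–Schwarz to get
$$\sum\varphi_i\le\sqrt{(8L/p)\,nKc}=4R .$$

For (c), the inner sum at $v$ is at most the probability of the following event: the maximizers with $v$ silenced all play one action at $x_v$, but $\pi^*$ plays another. On this event, silencing $v$ changes the set of maximizers. That requires $v$ to put a weight $w\neq0$ on some action $a$ with $|w|\ge|g_{(v,a)}|$.

Both $\Pr(|\xi|\ge|g|)$ and $\mathbf 1\{|g|\le1\}$ are at most $2\cdot2^{-|g|}$. So the event has probability at most $4p\sum_a\delta_{(v,a)}$. Now apply (a). ∎

## 4. From the pool to fresh contexts

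The state may depend on the pool in an arbitrary way, so we need bounds that hold for all states simultaneously. Write $Df=\mathbb E_{x\sim D}f(x)$, and define the truncated tie mass
$$E_j(x)=\sum_a\big(Q_j(x,a)-q_j(x,a)\big)\min\big(1,c_j/Q_j(x,a)\big).$$

**Lemma 4 (few ties on fresh contexts).** Fix $j$. With probability at least $1-e^{-L}$ over the pool and the epoch's variables $(x_t,A_t,U_t)$, the following holds. In every round, for every choice of bits, prices and balances that makes the state balanced,
$$n\,DE_j=O(R\log n).$$

*Proof.* **Step 1: labels.** We generate the pool sites in two stages. First draw independent labels $\alpha_v$. Each action has probability $2p$, and with the remaining probability $\alpha_v=\bot$. If $\alpha_v=\bot$, the site is silent. If $\alpha_v=a$, then coordinate $i=(v,a)$ fires with probability $\theta_i/2$, receives its unit weight with probability $\mu_i/2$, and otherwise receives weight 0.

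This produces the correct law, and *the law of the labels does not depend on the state*. Give each data site the label $\alpha_v=A_v$. Call a site *labelled* if $\alpha_v\neq\bot$, and let $V=\{v\le n:\alpha_v=\bot\}$. For a labelled site, write $\pi_v=\mathbf 1\{\pi(x_v)=\alpha_v\}$ and let $W_v$ be its total weight. Then $Z_j(\pi)=\sum_vW_v\pi_v$.

**Step 2: codes.** Let $m=1/c-1$, which is a nonnegative integer. A *code* $\kappa$ consists of:

- a round $t$ of the epoch;
- policies $\pi^0,\dots,\pi^m$;
- a set $B\subseteq[2n]$ and integers $(w_v)_{v\in B}$.

Its length is
$$|\kappa|=1+\ln n+\frac{\ln N}{c}+\sum_{v\in B}\big(\ln(6n)+|w_v|\ln2\big).$$
Since $\sum_{w\in\mathbb Z}2^{-|w|}=3$, we have $\sum_\kappa e^{-|\kappa|}\le e^{-1}(1+1/(2n))^{2n}\le1$.

Let $C$ be the set of labelled sites present at the start of round $t$. If $B\not\subseteq C$, put $f_\kappa=0$. Otherwise define
$$M_\kappa=\Big\{\pi\in\Pi:\ \pi_v=\pi^0_v\text{ for all }v\in C\setminus B,\quad\sum_{v\in B}w_v(\pi_v-\pi_v^0)=0\Big\},$$
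$$f_\kappa(x)=\frac{\mathbf 1\{\exists\pi\in M_\kappa:\ \pi(x)\ne\pi^0(x)\}}{1+\#\{1\le k\le m:\ \pi^k(x)=\pi^0(x)\}} .$$

Condition on the labels, the labelled pool contexts and the epoch's variables. Then each $f_\kappa$ is a fixed function, and $(x_v)_{v\in V}$ are i.i.d. from $D$. Every $f:\mathcal X\to[0,1]$ satisfies $De^{-f}\le e^{-Df/2}$. Therefore
$$\Gamma=\sum_\kappa\exp\Big(-|\kappa|+\sum_{v\in V}\big(\tfrac12Df_\kappa-f_\kappa(x_v)\big)\Big)$$
has expectation at most 1.

By Markov's inequality, with probability at least $1-e^{-L}$, the average of $\Gamma$ over the pool labels alone is at most $e^L$. Fix a pool and epoch variables for which this holds. This event does not refer to the state.

**Step 3: encoding the maximizers.** Fix a round and a balanced state. Draw the labels and the score, and let $M$ be the set of maximizers. Form a random code $\kappa$ for this round as follows:

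- $\pi^0=\pi^*$;
- $\pi^1,\dots,\pi^m$ are independent copies of $\pi^*$, independent of this draw;
- $B$ is the set of labelled sites at which $\pi_v$ is not constant over $\pi\in M$;
- $w_v=W_v$ for $v\in B$.

Then $M_\kappa=M$. Indeed, every maximizer agrees with $\pi^*$ on $C\setminus B$. A policy that agrees with $\pi^*$ there is a maximizer exactly when its score on $B$ equals that of $\pi^*$.

The term of $\Gamma$ indexed by this code is at most $\Gamma$. Take logarithms and then expectations. Jensen's inequality gives
$$\tfrac12\,\mathbb E\big[|V|\,Df_\kappa\big]\le\mathbb E\sum_{v\in V}f_\kappa(x_v)+\mathbb E|\kappa|+L.\tag{3}$$

**Step 4: the terms of (3).** Let $\omega(z)=\mathbb E[1/(1+\mathrm{Bin}(m,z))]$. Jensen's inequality and the identity $\omega(z)=c\,(1-(1-z)^{m+1})/z$ for $z>0$ give
$$\tfrac12\min(1,c/z)\le\omega(z)\le\min(1,c/z).$$

*The left side.* The event that $\pi^*(x)=a$ while some maximizer plays differently has probability $Q_j(x,a)-q_j(x,a)$. Hence $\mathbb Ef_\kappa(x)\ge E_j(x)/2$. Also $\mathbb E|V|\ge n/2$, $\operatorname{Var}|V|\le n/4$ and $0\le Df_\kappa\le1$. It follows that
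$$\mathbb E\big[|V|\,Df_\kappa\big]\ge\tfrac n4DE_j-\tfrac12\sqrt n .$$

*The pool sum.* Fix $i=(v,a)$ and write $Q=Q_j(x_v,a)$. Let $h$ be the probability that $v\in V$, $\pi^*(x_v)=a$, and some maximizer plays differently at $x_v$. Coordinate $i$ contributes $h\,\omega(Q)$ to the sum.

This event forces $g_i=0$, so $h\le\min(\tau_i,Q)$. Since $v$ is silent with probability at least $1/2$, we also have $Q\ge q_i^-/2$. Thus
$$h/Q\le\min(1,2\tau_i/q_i^-)\le3\tau_i/q_i^+ ,$$
and so $h\,\omega(Q)\le3\varphi_i$. By Lemma 3(b), the pool sum is $O(R)$.

*The code length.* A labelled site lies in $B$ exactly when its random weight equals $-g_i$, where $i=(v,\alpha_v)$. Given the label and the other sites, this has probability at most $2\cdot2^{-|g_i|}$. By Lemma 3(a),
$$\mathbb E|B|\le4p\sum_{\rm pool}\delta_i+2\sum_{\rm data}\delta_i=O(R).$$
Each weight satisfies $|W_v|\le1+|\xi_v|$, where $\xi_v$ is the site's copy of $\xi$. With $k=\lceil\log_2(2n)\rceil$, (1) gives
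$$\mathbb E\sum_{v\in B}|W_v|\le(k+1)\,\mathbb E|B|+2n\,\mathbb E(|\xi|-k)_+\le(k+1)\,\mathbb E|B|+2 .$$
Finally, $(\ln N)/c\le L/\gamma=R$. So $\mathbb E|\kappa|=O(R\log n)$.

Substituting these three bounds into (3) proves the lemma. ∎

Next we control the disagreement between learners. Let
$$H(x)=\sum_a\max_{1\le j\le J}\big(\min(Q_0(x,a),c_j)-Q_j(x,a)\big)_+\ \in[0,1].$$

**Lemma 5.** With probability at least $1-e^{-L}$ over the pool, for all mixtures $Q_0,\dots,Q_J$ of policies in $\Pi$,
$$n\,DH\le\sum_{v\le n}H(x_v)+O(R\log n).$$

*Proof.* We use Maurer's vector contraction inequality [11]. It states that if $h$ is $\rho$-Lipschitz for the Euclidean norm and the $\varepsilon$'s are independent uniform signs, then for any class of vector-valued functions $F$,
$$\mathbb E\sup_F\sum_v\varepsilon_vh(F(x_v))\le\sqrt2\,\rho\;\mathbb E\sup_F\sum_{v,k}\varepsilon_{vk}F_k(x_v).$$

The value $H(x)$ is a $2\sqrt K$-Lipschitz function of the vector $(Q_j(x,a))_{j,a}$. The supremum on the right splits over $j$, and each part is attained at a single policy. Each part therefore has expectation at most $\sqrt{2n\ln N}$.

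By symmetrization, the expected supremum of $nDH-\sum_vH(x_v)$ is at most $8(J+1)\sqrt{nK\ln N}$. By McDiarmid's inequality, the supremum exceeds its mean by more than $\sqrt{nL/2}$ with probability at most $e^{-L}$. ∎

For a state, define the *shortfall* at a context $x$ and the available *trading profit*:
$$\Lambda(x)=1-\sum_aq_0(x,a)+\sum_a\max_{j\ge1}\big(\min(q_0(x,a),c_j)-q_j(x,a)\big)_+\ \in[0,1],$$
$$\Delta=\frac1n\sum_{i\ \rm pool}\ \max_{j\ge1}\big(q^-_{0,i}-q^+_{j,i}\big)_+ .$$

**Lemma 6 (profit covers shortfall).** On the events of Lemma 4 for all $j$ and of Lemma 5, every balanced state satisfies
$$n\,D\Lambda\le n\Delta+O(R\log^2n).$$

*Proof.* For $0\le y\le z$, concavity gives $\min(y,c)\ge(y/z)\min(z,c)$. Hence
$$\min(z,c)-\min(y,c)\le(z-y)\min(1,c/z).\tag{4}$$
Also, $(\min(z,c)-y)_+=(\min(z,c)-\min(y,c))_+$ for all $y$ and $z$.

Using these facts, together with $q_j\le Q_j$ and $E_0(x)=1-\sum_aq_0(x,a)$, we get
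$$\Lambda\le H+\sum_{j=0}^JE_j .$$
By Lemmas 4 and 5, it remains to show that $\sum_vH(x_v)\le n\Delta+O(R\log n)$.

For a pool coordinate $i=(v,a)$, write $Q_{j,i}=Q_j(x_v,a)$. Telescope through the values $Q_{0,i},\,q^-_{0,i},\,q^+_{j,i},\,q^-_{j,i},\,Q_{j,i}$, each truncated at $c_j$, and apply (4). This gives
$$\big(\min(Q_{0,i},c_j)-Q_{j,i}\big)_+\le(Q_{0,i}-q^-_{0,i})_++(q^-_{0,i}-q^+_{j,i})_++\varphi_{j,i}+(q^-_{j,i}-Q_{j,i})_+ .$$

Now maximize over $j\ge1$ and sum over $i$. The second terms contribute at most $n\Delta$. The third and fourth contribute $O(JR)$, by Lemma 3(b) and (c). For the first terms,
$$\sum_i(Q_{0,i}-q^-_{0,i})_+=\sum_v\Big(1-\sum_aq^-_{0,(v,a)}\Big)+\sum_i(q^-_{0,i}-Q_{0,i})_+ .$$
The quantity $1-\sum_aq^-_{0,(v,a)}$ is the probability that the maximizers disagree at $x_v$ when $v$ is silent. It is at most $\sum_a\tau_{0,(v,a)}=\sum_a\varphi_{0,(v,a)}$. So both sums on the right are $O(R)$, by Lemma 3. ∎

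## 5. Proof of Theorem 1

Fix an epoch with $n\ge64KL$. Sums over $t$ run over its rounds. Let $\Lambda_t$ and $\Delta_t$ refer to the state after step 1 of round $t$. They are determined before $x_t$ is drawn. Let $\Psi=\sum_j\Phi_j$.

We work on the event that the epoch is accurate, the conclusions of Lemmas 4 and 5 hold, and every learner $j$ receives at most $2nKp_j$ data sites. Since $nKp_j\ge2R\ge3L$, Chernoff's bound shows that the last condition fails with probability at most $e^{-L}$ for each $j$.

### 5.1 Accounting for the potential

**Initial value.** Summing the geometric series shows that $\mathbb Ee^{z\xi}\le1+7z^2$ for $|z|\le1/2$. Initially each pool site contributes $\xi$ to a fixed policy's score with probability $4Kp_j^2$, and contributes 0 otherwise. Taking $z=\gamma/p_j\le1/2$ gives
$$\Phi_j\le\frac1{p_j}\Big(\frac{\ln N}z+28nKp_j^2z\Big)\le29R .$$

**Prices.** Each price is raised at most $\lceil\log_2n\rceil$ times. By Lemma 1(a), each raise costs at most $3\gamma$ for a pool coordinate and $3\gamma/p_j$ for a data coordinate. Introducing the noise of a new data site costs at most $\gamma/p_j$.

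A learner has $nK$ pool coordinates and at most $2nKp_j$ data coordinates. So these operations raise $\Psi$ by $O(R\log^2n)$ in total.

**Trades.** We claim that step 3 lowers $\Psi$ by at least $\Delta_t-6K\gamma$.

By accuracy, a coordinate $i$ traded with learner $j$ has $q^+_{j,i}\le q^-_{0,i}$. Its margin $q^-_{0,i}-q^+_{j,i}$ is within $2\gamma$ of the best margin over all learners. An untraded coordinate has best margin at most $4\gamma$.

Move the balances linearly from their old values to their new values over a unit time interval. By Lemma 1(b), the initial rate of decrease of $\Psi$ is at least $\Delta_t-4K\gamma$. By Lemma 1(d), this rate changes along the way by at most
$$\frac2n\sum_i\sqrt{2q^-_{0,i}/n}\le2\sqrt{2K/n}\le2K\gamma .$$
This proves the claim.

**Recorded losses.** For an action $a$ that has a level in round $t$, put
$$z_a=\Big(\min\big(u_a,\ q_{j(a)}(x_t,a)\big)-\sqrt{2u_a/n}\Big)_+ ,$$
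where $q_{j(a)}$ is evaluated before trading. For other actions put $z_a=0$. The function $y\mapsto(y-\sqrt{2y/n})_+$ is nondecreasing. So by Lemma 1(d), the value of $q_{j(a)}(x_t,a)$ after trading is at least $z_a$.

Let $Y_t=1$ if a bit equal to 1 is recorded in round $t$, and $Y_t=0$ otherwise. Define
$$\tilde\ell_t(a)=\frac{Y_t\,\mathbf 1\{A_t=a\}}{p(a)},\qquad G_t=\sum_az_a\tilde\ell_t(a).$$
Insert each new data site by adding first its fixed weight and then its noise. The noise has already been charged. By Lemma 1(c), the fixed weights lower $\Psi$ by at least $G_t$.

**Final value.** For every $\pi\in\Pi$ we have $\Phi_j\ge\mathbb EZ_j(\pi)/p_j$. The noise has mean zero. A trade at $(v,a)$ contributes $-\mathbf 1\{\pi(x_v)=a\}/n$ to this lower bound for learner 0, and the opposite amount for its partner. Hence at the end of the epoch
$$\Psi\ge-\sum_t\tilde\ell_t(\pi(x_t)).$$

Combining these bounds, for every $\pi\in\Pi$,
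$$\sum_t(G_t+\Delta_t)\le\sum_t\tilde\ell_t(\pi(x_t))+O(R\log^2n).\tag{5}$$

### 5.2 The loss in one round

Let $\mathbb E_t$ condition on everything up to and including the choice of $\ell_t$. For an action with a level,
$$\Pr\nolimits_t(Y_t=1,\ A_t=a)=(p(a)-\gamma)\,\ell_t(a).$$
The ratio $u_a/p(a)$ is at most 2 at levels $j\ge1$, and it equals $4Ku_a$ at level 0. Since $z_a\le u_a$ and $\sum_au_a\le1$, it follows that
$$\mathbb E_tG_t\ge\sum_az_a\ell_t(a)-6K\gamma,\qquad \mathbb E_tG_t^2\le4K.\tag{6}$$

An action with no level has $u_a<4\gamma$. An action of level $j$ has $u_a\le c_j$, so accuracy gives
$$u_a-z_a\le\big(\min(q_0(x_t,a),c_j)-q_j(x_t,a)\big)_++\gamma+\sqrt{2u_a/n}.$$
The first term on the right vanishes when $j=0$. The mass added to action 1 is at most $1-\sum_aq_0(x_t,a)+K\gamma$. Also $\sum_a\sqrt{2u_a/n}\le K\gamma$. Summing over actions and using (6),
$$\mathbb E_t\,\ell_t(a_t)\le\mathbb E_tG_t+\Lambda_t(x_t)+O(K\gamma).\tag{7}$$

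### 5.3 Concentration

Each of the following four statements fails with probability at most $e^{-L}$. Their proofs do not use the event fixed at the start of this section.

1. $\sum_t\ell_t(a_t)\le\sum_t\mathbb E_t\ell_t(a_t)+R$. This is the Azuma–Hoeffding inequality.

2. $\sum_t\Lambda_t(x_t)\le\sum_tD\Lambda_t+R$. This is also Azuma–Hoeffding.

3. $\sum_t\mathbb E_tG_t\le\sum_tG_t+3R$. Indeed, $G_t\ge0$ and (6) give $\mathbb E_te^{-\gamma G_t}\le\exp(-\gamma\mathbb E_tG_t+2K\gamma^2)$. Apply Markov's inequality to the resulting supermartingale.

4. For all $\pi\in\Pi$, $\sum_t\tilde\ell_t(\pi(x_t))\le\sum_t\ell_t(\pi(x_t))+2R$. To see this, let $a=\pi(x_t)$ have a level, and put $z=\gamma/p(a)\le1/2$. Since $(1-z)(e^z-1)\le z$,
$$\mathbb E_te^{\gamma\tilde\ell_t(a)}=1+p(a)\,\ell_t(a)(1-z)(e^z-1)\le e^{\gamma\ell_t(a)} .$$
If $a$ has no level, then $\tilde\ell_t(a)=0$ and the same upper bound holds. Apply Markov's inequality and a union bound over $\Pi$.

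### 5.4 Conclusion

Apply statements 1–3 with (7), then Lemma 6, then (5) with statement 4. For every $\pi\in\Pi$,
$$\begin{aligned}
\sum_t\ell_t(a_t)&\le\sum_t(G_t+D\Lambda_t)+O(R)\\
&\le\sum_t(G_t+\Delta_t)+O(R\log^2n)\\
&\le\sum_t\ell_t(\pi(x_t))+O(R\log^2n).
\end{aligned}$$

We excluded $2J+8\le n$ events in this epoch, each of probability at most $e^{-L}$. Over all epochs, the failure probability is at most $2Te^{-L}\le\beta$. The values $R=\sqrt{nKL}$ sum to $O(\sqrt{TKL})$ over $n=1,2,4,\dots$. This proves the regret bound.

**Oracle calls.** Given a draw of the score, let $w$ be an integer exceeding the sum of the absolute weights. Let $\mathrm{val}(y)$ be the oracle's value after adding weight $y$ on $(x,a)$. The gap $g$ at $(x,a)$ is either infinite or satisfies $|g|<w$. It is therefore determined by three calls, since
$$\mathrm{val}(w)-\mathrm{val}(0)=(w+\min(g,0))_+,\qquad \mathrm{val}(0)-\mathrm{val}(-w)=\min(w,g_+).$$

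Recomputing all estimates of one learner takes $O(n^2K^2)$ calls. This happens once per price raise, and $O(1)$ further times per learner in each round. That is $O(nK\log^2n)$ times in an epoch. Summing over epochs gives $O(K^3T^3\log^2T)$ calls. Each call has at most one triple per site and one extra triple. The remaining work is sampling and polynomially many arithmetic operations. ∎

## 6. Proof of Corollary 2

Let $m=\lceil T^2/\beta\rceil$. Draw $m$ auxiliary points i.i.d. from $D$, for the analysis only, and let $D'$ be their empirical distribution. Natarajan's lemma [12] states that $\Pi$ has at most $N=m^dK^{2d}$ distinct restrictions to these points.

Run the algorithm with this $N$ and with confidence parameter $\beta/2$. It does not use the context distribution, and the oracle's answers depend only on the restriction of $\Pi$ to the observed contexts. So, conditionally on the auxiliary points, Theorem 1 applies to contexts drawn from $D'$.

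The probability that $T$ such draws select the same auxiliary index twice is at most $T^2/(2m)\le\beta/2$. Hence their unconditional law is within total variation distance $\beta/2$ of $D^T$. The regret bound therefore holds under $D$ with probability at least $1-\beta$, and $\log(NT/\beta)=O(d\log(KT/\beta))$. ∎
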